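\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\ZE}{\textsc{0-Extension}}
\newcommand{\ESM}{\textsc{Edge Steiner Multicut}}
\newcommand{\EMWC}{\textsc{Edge Multiway Cut}}

\begin{document}
\title{Polynomial-Size Sparsifiers for Multicuts, Flows, and 0-Extensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider an undirected graph with unit capacities and a set of terminals of total degree~$C$. The goal is to replace it by a small graph that approximately preserves all multicuts and all multicommodity flows between the terminals. For flows, the best known size for a constant approximation factor is $C^{O(\log\log C)}$ [Chuzhoy, STOC 2012].

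We show that polynomial size suffices for every factor greater than one. Our sparsifiers are contractions of the input and are computed in deterministic polynomial time. They also preserve the cost of a minimum 0-extension into every metric space.
\begin{itemize}
\item For the factor $1+\eps$, we need $C^{O(\eps^{-1}\log(2/\eps))}$ edges. This gives polynomial-size $(1+\eps)$-approximate kernels for \ESM, \EMWC, and \ZE.
\item For the factor $O(\delta^{-2})$, we need only $O(C^{1+\delta})$ edges.
\item For general metrics the error cannot be removed. Exact sparsifiers need $2^{\Omega(C)}$ edges, and \ZE{} has no polynomial kernel for the parameter cost plus number of labels, unless $\mathsf{NP}\subseteq\mathsf{coNP}/\mathsf{poly}$.
\end{itemize}
\end{abstract}

\section{Introduction}

In many cut problems the graph is large, while the requirements concern only a few terminals. One then wants to know how much of the graph is needed to describe the ways in which the terminals can be separated. For cuts with two sides, the cut-covering lemma of Kratsch and Wahlstr\"om~\cite{KW} shows that $O(C^3)$ edges are enough, where $C$ is the total degree of the terminals.

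Less is known for more general requirements. In \ESM{} we are given $t$ terminal sets of size at most $p$, and must delete at most $k$ edges so that no set stays within one component. Bringmann, Hermelin, Mnich, and van Leeuwen~\cite{BHML} classified the parameterized complexity of this problem. They asked for a polynomial kernel for $k+t+p$, and proposed the study of more general problems.

In this paper we compress the graph for all such requirements at once, including the fractional ones that arise in linear programming relaxations. The common language for them is the following problem, which goes back to Karzanov~\cite{Kar}.

\bigskip
\noindent\fbox{\begin{minipage}{.96\linewidth}
\ZE

\smallskip
\emph{Input:} A multigraph $G$, terminals $T\subseteq V(G)$, a finite metric space $(D,\mu)$ of labels, a map $\tau:T\to D$, and an integer $k$.

\emph{Question:} Does $\tau$ extend to a labeling $\varphi:V(G)\to D$ whose cost $\sum_{uv\in E(G)}\mu(\varphi(u),\varphi(v))$ is at most $k$?
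\end{minipage}}
\bigskip

We write $\opt_G(\mu,\tau)$ for the minimum cost. In statements about kernels, $\mu$ is integer-valued. If all nonzero distances are one, then $\opt_G(\mu,\tau)$ is the size of a minimum multiway cut for the partition of $T$ given by $\tau$.

A \emph{network} $(G,T)$ is an undirected multigraph with unit edge capacities and a set of terminals. Its \emph{capacity} is $C=\sum_{v\in T}\deg(v)$. A graph $H$ with $T\subseteq V(H)$, possibly edge-weighted, is a \emph{metric sparsifier of quality $q$} if
\[
\opt_G(\mu,\tau)\le \opt_H(\mu,\tau)\le q\cdot \opt_G(\mu,\tau)\qquad\text{for all $(D,\mu)$ and all $\tau$.}
\]
It is a \emph{flow sparsifier of quality $q$} if every set of demands between terminals that is fractionally routable in $G$ is routable in $H$, and every such set that is routable in $H$ is routable in $G$ with congestion $q$.

Chuzhoy~\cite{Chu} constructed flow sparsifiers of constant quality and size $C^{O(\log\log C)}$, in time exponential in $C$. To our knowledge, it has since been open whether polynomial size is possible for any constant quality.

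\subsection{Our Contribution}

We obtain polynomial size for every quality above one, and almost linear size for constant quality. We also show that metric sparsifiers of polynomial size cannot be exact. Table~\ref{tab} compares these results with earlier ones.

\begin{table}[t]
\centering\small
\begin{tabular}{llll}
\toprule
preserves & quality & size & \\
\midrule
two-sided cuts & $1$ & $O(C^3)$ & \cite{KW}\\
multiway cuts & $2$ & $O(C^3)$ & \cite{Wah}\\
multiway cuts & $1$ & $C^{O(\log C)}$ & \cite{Wah,ESW}\\
flows & $O(1)$ & $C^{O(\log\log C)}$ & \cite{Chu}\\
${}^\star$flows and all metrics & $1+\eps$ & $C^{O(\eps^{-1}\log(2/\eps))}$ & Thm.~\ref{thm:eps}\\
${}^\star$flows and all metrics & $O(\delta^{-2})$ & $O(C^{1+\delta})$ & Thm.~\ref{thm:lin}\\
${}^\star$all metrics & $1$ & $2^{\Omega(C)}$ is necessary & Thm.~\ref{thm:lower}\\
\bottomrule
\end{tabular}
\caption{Sparsifiers for networks of capacity $C$. A star indicates a result of this paper.}
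\label{tab}
\end{table}

\begin{theorem}\label{thm:eps}
Given a network of capacity $C$ and $0<\eps\le1$, one can compute a graph with $C^{O(\eps^{-1}\log(2/\eps))}$ edges that is both a flow sparsifier and a metric sparsifier of quality $1+\eps$.
\end{theorem}

\begin{theorem}\label{thm:lin}
Given a network of capacity $C$ and $0<\delta\le1$, one can compute a graph with at most $2C^{1+\delta}$ edges that is both a flow sparsifier and a metric sparsifier of quality $O(\delta^{-2})$.
\end{theorem}

Both algorithms are deterministic, and run in time polynomial in the size of $G$ and in $1/\eps$ or $1/\delta$. They only contract sets of non-terminals.

\begin{theorem}\label{thm:lower}
\begin{enumerate}
\item For every $d$ there is a network of capacity $O(d)$, and an $\eps=\Omega(d^{-2})$, such that every metric sparsifier of quality $1+\eps$ has $2^{\Omega(d)}$ edges.
\item \ZE{} has no polynomial kernel for the parameter $k+|D|$, unless $\mathsf{NP}\subseteq\mathsf{coNP}/\mathsf{poly}$.
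\end{enumerate}
\end{theorem}

The first part is unconditional and applies to arbitrary weighted sparsifiers. It shows that the size in Theorem~\ref{thm:eps} cannot be polynomial in $C/\eps$. It also shows that the quasi-polynomial bounds for multiway cuts do not extend to general metrics. The second part contrasts with the following consequence of Theorem~\ref{thm:eps}.

\begin{corollary}\label{cor:kernel}
For every fixed $\eps>0$, there are $(1+\eps)$-approximate kernels of polynomial size for \ESM{} with parameter $k+t+p$, for \EMWC{} with parameter $k$, and for \ZE{} with parameter $k+|D|$.
\end{corollary}

For \ESM{} this answers the kernel question of~\cite{BHML} up to the factor $1+\eps$. We do not give an exact kernel for that problem.

The upper bounds follow Chuzhoy's plan~\cite{Chu} of partitioning the graph into sets that can imitate a single vertex. The difficulty lies in a set that cannot do so, yet has no sparse cut. Such sets exist because of the logarithmic gap between flows and cuts. We split such a set into many parts at once, guided by a dual metric, and measure the parts by the $\ell_{1+\delta}$-norm of their boundary sizes. Our main tool is a low-diameter decomposition whose loss in this norm is $O(1/\delta)$, independently of the size of the graph.

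For the lower bound, we use a metric to impose order constraints along a narrow graph of exponential length. These constraints force every optimal labeling to follow one root-to-leaf path of a binary tree.

\subsection{Related Work}

Moitra~\cite{Moi} and Leighton and Moitra~\cite{LM} initiated the study of cut and flow sparsifiers on the vertex set $T$. There, quality $O(\log|T|/\log\log|T|)$ is possible, but constant quality is not. With additional vertices and arbitrary capacities, Andoni et al.~\cite{AGK} obtained quality $1+\eps$ for quasi-bipartite graphs. Krauthgamer and Mosenzon~\cite{KM} showed that the size of an exact flow sparsifier is not bounded by a function of $|T|$.

For multiway cuts, Wahlstr\"om~\cite{Wah} proved that exact sparsifiers of size $C^{O(\log C)}$ exist. Eiben, Sharma, and Wahlstr\"om~\cite{ESW} recently gave a deterministic polynomial-time construction of this size, which also covers node cuts. Reidl and Wahlstr\"om~\cite{RW} gave polynomial kernels for \ZE{} for every fixed number of labels, with an exponent that grows with $|D|$. By Theorem~\ref{thm:lower}, this cannot be improved to a polynomial in $k+|D|$.

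We use several known techniques. These are region growing~\cite{LR,GVY}, the uncrossing of covers by Svitkina and Tardos~\cite{ST}, and splitting along sparse cuts as in~\cite{Chu}. Choosing radii by local volume growth is familiar from metric embeddings~\cite{FRT,MN}. Encoding hard problems by order constraints goes back to Pratt and Tiuryn~\cite{PT}.

\subsection{Organization}

Section~\ref{sec:easy} collects basic facts, and Section~\ref{sec:ldd} proves the decomposition lemma. Theorems~\ref{thm:eps} and~\ref{thm:lin} and Corollary~\ref{cor:kernel} are proved in Section~\ref{sec:upper}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Section~\ref{sec:disc} lists open problems.

\section{Easy and Known Results}\label{sec:easy}

For $S\subseteq V(G)$, let $c(S)$ be the number of edges of $G$ with exactly one end in $S$. We call these edges the \emph{boundary} of $S$. The first lemma holds in every graph, and lets us work with covers instead of partitions.

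\begin{lemma}[\cite{ST}]\label{lem:uncross}
Given vertex sets $A_1,\dots,A_m$, one can find in polynomial time pairwise disjoint sets $A_i'\subseteq A_i$ with the same union, such that $c(A_i')\le c(A_i)$ for all $i$.
\end{lemma}
\begin{proof}
Any two sets satisfy $c(A\setminus B)+c(B\setminus A)\le c(A)+c(B)$. So if two of our sets intersect, then one of them can give up the intersection without its boundary growing. Sets only shrink, and hence each pair is treated at most once.
\end{proof}

We next define the sets that we contract. For $u\in S$, let $b_S(u)$ be the number of boundary edges of $S$ at $u$. Thus $\sum_{u\in S}b_S(u)=c(S)$.

\begin{definition}
Let $q\ge1$. A nonempty set $S\subseteq V(G)\setminus T$ is \emph{$q$-collapsible} if there is a probability distribution $\nu$ on $S$ such that one can send $b_S(u)\nu(v)$ units of flow from $u$ to $v$, simultaneously for all $u,v\in S$, within $G[S]$ and with congestion at most $q$.
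\end{definition}

Singletons and sets with empty boundary are always collapsible.

\begin{lemma}\label{lem:contract}
Let $H$ be obtained by contracting every part of a partition of $V(G)\setminus T$ into $q$-collapsible sets, keeping parallel edges and dropping loops. Then $H$ is a flow sparsifier and a metric sparsifier of quality $q$.
\end{lemma}
\begin{proof}
A labeling of $H$ is a labeling of $G$ with the same cost, and a flow in $G$ induces a flow in $H$. It remains to prove the two converse bounds.

For each part $S$, draw a \emph{center} from its distribution $\nu$. Each terminal is its own center. For each boundary edge of $S$, with end $u\in S$, draw a path from $u$ to the center in proportion to the flow between them. This extends every edge $e$ of $H$ to a walk $W_e$ in $G$ between the centers of its ends. In total, these walks use each edge of $H$ once. They use each edge inside a part at most $q$ times in expectation.

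Given a labeling $\varphi$ of $G$, give each vertex of $H$ the label of its center. By the triangle inequality, $e$ costs at most as much as $W_e$ does under $\varphi$. The expected total is therefore at most $q$ times the cost of $\varphi$.

Given a flow in $H$ of congestion one, replace each edge $e$ by $W_e$, and average over the random choices. This routes the same demands in $G$ with congestion at most $q$.
\end{proof}

Giving $e$ the expected length of $W_e$ shows a little more. Every length function on $G$ yields one on $H$ with at most $q$ times the total length, and with no smaller terminal distances. Hence $H$ also preserves fractional multicuts and fractional Steiner multicuts~\cite{KPRT} within the factor $q$.

\begin{lemma}\label{lem:dual}
Let $G[S]$ be connected. In polynomial time one can either conclude that $S$ is $q$-collapsible, or find nonnegative lengths on the edges of $G[S]$, of total $\Lambda>0$, whose shortest-path distances satisfy
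\begin{equation}\label{eq:dual}
\sum_{u\in S}b_S(u)\,\dist(u,v)>q\Lambda\qquad\text{for all }v\in S.
\end{equation}
\end{lemma}
\begin{proof}
Minimizing the congestion over $\nu$ and the flow is a linear program of polynomial size. By duality, its value is the maximum, over all length functions of total one, of the least total length of such a flow. For fixed lengths, the cheapest choice concentrates $\nu$ on one vertex $v$ and uses shortest paths. Its total length is the left side of~\eqref{eq:dual}. So if the value exceeds $q$, an optimal dual solution is as required.
\end{proof}

\section{Low-Diameter Decompositions without Logarithmic Loss}\label{sec:ldd}

In this section we fix a connected multigraph with nonnegative edge lengths of total $\Lambda>0$. Let $\partial(A)$ be the number of its edges that leave $A$, and let $B(v,x)=\{u:\dist(v,u)\le x\}$. Define
\[
\vol(v,\rho)=\int_0^\rho\partial(B(v,x))\,dx .
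\]
Each edge contributes at most its length, so $\vol(v,\rho)\le\Lambda$.

\begin{lemma}\label{lem:pack}
If $v_1,\dots,v_m$ have pairwise distances greater than $2\rho$, then $\sum_i\vol(v_i,\rho)\le\Lambda$.
\end{lemma}
\begin{proof}
The balls $B(v_i,\rho)$ are disjoint, and an edge contributes only for a ball that contains one of its ends. Suppose that $uu'$ contributes for two balls, with $u\in B(v_i,\rho)$ and $u'\in B(v_j,\rho)$. Its contributions sum to at most $2\rho-\dist(v_i,u)-\dist(v_j,u')$. This is less than its length, because $\dist(v_i,v_j)>2\rho$.
\end{proof}

A partition of an $n$-vertex graph into sets of radius $r$ may have to cut $\Omega((\Lambda/r)\log n)$ edges. The next lemma shows that the logarithm disappears in every norm above the $\ell_1$-norm.

\begin{lemma}\label{lem:ldd}
Let $r>0$, and let $1/\delta$ be a positive integer. In polynomial time one can find a partition $\mathcal P$ of the vertices such that every part lies in a ball of radius $r$, and
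\[
\Bigl(\sum_{P\in\mathcal P}\partial(P)^{1+\delta}\Bigr)^{1/(1+\delta)}\le\frac{1280}{\delta}\cdot\frac{\Lambda}{r}.
\]
\end{lemma}
\begin{proof}
If some ball of radius $r$ contains all vertices, we take a single part. Assume otherwise. By connectivity, $\vol(v,\rho)\ge\rho$ for all $v$ and all $\rho\le r$. For $s\ge0$ put
\[
r_s=4^{-s}r,\qquad \lambda_s=2^{-5s/\delta}.
\]
The \emph{level} of $v$ is the least $s\ge1$ with $\vol(v,r_s)\ge\lambda_s\Lambda$. Since $\lambda_s\le32^{-s}$, this inequality holds as soon as $8^s\ge\Lambda/r$. So every vertex has a level.

Fix $s$. We cover the vertices of level $s$ in two ways. In the first cover every set has a small boundary, and in the second the boundaries have a small sum.

Choose a maximal set $Z$ of level-$s$ vertices with pairwise distances greater than $2r_s$. Every vertex of level $s$ is within distance $2r_s$ of $Z$. By Lemma~\ref{lem:pack}, $|Z|\le1/\lambda_s$.

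\medskip\noindent\textbf{The first cover.}
Each $v\in Z$ has $\vol(v,4r_s)\le\lambda_{s-1}\Lambda$. For $s>1$ this follows from the definition of the level, and for $s=1$ from $\lambda_0=1$. By averaging, some ball $B_v$ around $v$ with radius in $[3r_s,4r_s]$ satisfies
\begin{equation}\label{eq:max}
\partial(B_v)\le\lambda_{s-1}\Lambda/r_s .
\end{equation}

\noindent\textbf{The second cover.}
Let $R$ be the set of all vertices, and process the vertices $v\in Z$ one at a time. Let $f(x)$ be the number of edges between $R\cap B(v,x)$ and $R\setminus B(v,x)$, where distances are still measured in the whole graph. Put
\[
w(x)=\lambda_s\Lambda+\int_{2r_s}^{x}f(y)\,dy\le2\Lambda .
\]
There is an $x\in[2r_s,3r_s]$ with $f(x)\le\frac{5s}{\delta r_s}w(x)$. Otherwise, integrating $(\ln w)'=f/w$ would give $w(3r_s)\ge e^{5s/\delta}\lambda_s\Lambda>2\Lambda$. Set $P_v=R\cap B(v,x)$, and remove $P_v$ from $R$.

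The sets $P_v$ cover level $s$, and $P_v\subseteq B_v$. An edge contributes to the integral in the chosen value $w(x)$ only in the step in which the first of its ends is removed from $R$. Hence the chosen values $w(x)$ sum to at most $|Z|\lambda_s\Lambda+\Lambda\le2\Lambda$. An edge that leaves some $P_v$ is counted by the chosen $f(x)$ in that same step, and it leaves at most two of the sets. Therefore
\begin{equation}\label{eq:sum}
\sum_{v\in Z}\partial(P_v)\le\frac{20s}{\delta}\cdot\frac{\Lambda}{r_s}.
\end{equation}

\noindent\textbf{Combining the covers.}
Let $A_v$ be whichever of $P_v$ and $B_v$ has the smaller boundary. The sets $A_v$ cover level $s$, lie in balls of radius $r$, and satisfy both~\eqref{eq:max} and~\eqref{eq:sum}. Using $\delta\le1$ and $\lambda_{s-1}^\delta=32^{1-s}$, we get
\[
\sum_{v\in Z}\partial(A_v)^{1+\delta}
\le\frac{20s}{\delta}\,\lambda_{s-1}^{\delta}\Bigl(\frac{\Lambda}{r_s}\Bigr)^{1+\delta}
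\le\frac{640}{\delta}\cdot\frac{s}{2^s}\Bigl(\frac{\Lambda}{r}\Bigr)^{1+\delta}.
\]
The sum over all levels is at most $\frac{1280}{\delta}(\Lambda/r)^{1+\delta}$. The sets from all levels cover the graph, and Lemma~\ref{lem:uncross} turns them into the required partition.

Each radius is found by scanning the distances from one vertex, so the construction takes polynomial time.
\end{proof}

\section{Sparsifiers of Polynomial Size}\label{sec:upper}

Both upper bounds use the same algorithm, with different values of a quality $q$ and an exponent $\gamma>1$. A \emph{good split} of $S$ is a partition $\mathcal P$ of $S$ into at least two nonempty sets with
\[
\sum_{P\in\mathcal P}c(P)^\gamma\le c(S)^\gamma .
\]

\begin{lemma}\label{lem:frame}
Suppose that one can find a good split in polynomial time for every set $S\subseteq V(G)\setminus T$ that induces a connected graph and is not $q$-collapsible. Then one can compute in polynomial time a flow and metric sparsifier of quality $q$ with at most $2C^\gamma$ edges.
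\end{lemma}
\begin{proof}
Start with the single part $V(G)\setminus T$. Replace a disconnected part by its components, which is a good split. Replace a connected part that is not $q$-collapsible by a good split; Lemma~\ref{lem:dual} recognizes such parts. After fewer than $|V(G)|$ steps all parts are $q$-collapsible, and we contract them by Lemma~\ref{lem:contract}. Isolated non-terminals are discarded.

Throughout, $\sum_Sc(S)^\gamma\le C^\gamma$. The numbers $c(S)$ are integers, so also $\sum_Sc(S)\le C^\gamma$. Every remaining edge leaves a part or joins two terminals. Thus at most $C^\gamma+C$ edges remain.
\end{proof}

\subsection{Sets That Are Not Collapsible}

Let $G[S]$ be connected, and suppose that $S$ is not $q$-collapsible. Then $c(S)>0$. Take the lengths of Lemma~\ref{lem:dual}, and use the notation of Section~\ref{sec:ldd} for the graph $G[S]$. For $A\subseteq S$ write $b(A)=\sum_{u\in A}b_S(u)$, so that
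\[
c(A)=b(A)+\partial(A).
\]
Choose a number $\alpha$ with $1/q<\alpha<1$, and put
\[
r=\Bigl(q-\frac1\alpha\Bigr)\frac{\Lambda}{c(S)} .
\]

\begin{lemma}\label{lem:ball}
For every $v\in S$ there is a ball $A_v\supseteq B(v,r)$ around $v$ with $\partial(A_v)<\alpha\, b(S\setminus A_v)$.
\end{lemma}
\begin{proof}
By~\eqref{eq:dual},
\[
\int_r^\infty b(S\setminus B(v,x))\,dx
\ \ge\ \sum_{u\in S}b_S(u)\dist(u,v)-r\,c(S)
\ >\ \frac{\Lambda}{\alpha}
\ \ge\ \frac1\alpha\int_r^\infty\partial(B(v,x))\,dx .
\]
Hence the ball of some radius $x\ge r$ has the claimed property.
\end{proof}

We find these balls by trying all radii. If one of them contains half of the boundary of $S$, it already gives a good split.

\begin{lemma}\label{lem:sparse}
Suppose that $\bigl(\frac{1+\alpha}{2}\bigr)^\gamma\le\frac12$. If $b(A_v)\ge c(S)/2$, then $\{A_v,S\setminus A_v\}$ is a good split.
\end{lemma}
\begin{proof}
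Let $x=b(S\setminus A_v)/c(S)$. Then $0<x\le1/2$, and both sets are nonempty. By Lemma~\ref{lem:ball},
\[
\frac{c(A_v)^\gamma+c(S\setminus A_v)^\gamma}{c(S)^\gamma}\le(1-x+\alpha x)^\gamma+(x+\alpha x)^\gamma .
\]
The right side is convex in $x$. It equals $1$ at $x=0$, and is at most $1$ at $x=1/2$.
\end{proof}

Both of our parameter choices will satisfy the assumption of Lemma~\ref{lem:sparse}. It then remains to find a good split when
\begin{equation}\label{eq:spread}
b(A_v)<c(S)/2\qquad\text{for all }v\in S .
\end{equation}

\subsection{Quality $1+\eps$}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Set
\[
q=1+\eps,\qquad \alpha=\frac1{1+\eps/2},\qquad \gamma=2+\frac{12}{\eps}\ln\frac{2561}{\eps}.
\]
Then $\alpha\le1-\eps/3$, and so $(\frac{1+\alpha}2)^\gamma\le(1-\eps/6)^\gamma\le\frac12$. We may therefore assume~\eqref{eq:spread}. With Lemma~\ref{lem:ball}, it gives
\begin{equation}\label{eq:drop}
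c(A_v)<c(S)-(1-\alpha)\,b(S\setminus A_v)\le(1-\eps/6)\,c(S)\qquad\text{for all }v\in S.
\end{equation}

Apply Lemma~\ref{lem:ldd} to $G[S]$ with $\delta=1$. We have $\Lambda/r=2c(S)/\eps$ and $\sum_Pb(P)=c(S)$. The triangle inequality for the $\ell_2$-norm yields
\begin{equation}\label{eq:two}
\Bigl(\sum_Pc(P)^2\Bigr)^{1/2}\le c(S)+\frac{2560}{\eps}c(S)\le\frac{2561}{\eps}c(S).
\end{equation}
Every part $P$ lies in some ball $B(v,r)$, and hence in $A_v$. Replace $P$ by $A_v$ if $c(A_v)<c(P)$. Then apply Lemma~\ref{lem:uncross} in $G$ to the resulting cover of $S$.

We obtain a partition $\mathcal P'$ of $S$ that still satisfies~\eqref{eq:two}. By~\eqref{eq:drop}, each of its parts has $c(P)\le(1-\eps/6)c(S)$. In particular no part equals $S$, and
\[
\sum_{P\in\mathcal P'}c(P)^\gamma\le(1-\eps/6)^{\gamma-2}\Bigl(\frac{2561}{\eps}\Bigr)^2c(S)^\gamma\le c(S)^\gamma .
\]
So $\mathcal P'$ is a good split, and Lemma~\ref{lem:frame} completes the proof.
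\end{proof}

\subsection{Almost Linear Size}

\begin{proof}[Proof of Theorem~\ref{thm:lin}]
After decreasing $\delta$ by a factor of at most two, we may assume that $1/\delta$ is an integer. Set
\[
\alpha=\frac{\delta^2}{5120},\qquad q=\frac2\alpha,\qquad\gamma=1+\delta .
\]
Then $(1+\alpha)^\gamma\le1+3\alpha\le2^\delta$, which is the assumption of Lemma~\ref{lem:sparse}. We may again assume~\eqref{eq:spread}.

Let $\mathcal P$ be the partition of $S$ from Lemma~\ref{lem:ldd}. Every part lies in some $A_v$, and so has $b(P)<c(S)/2$. Hence there are at least two parts, and $\sum_Pb(P)^\gamma\le2^{-\delta}c(S)^\gamma$. Here $\Lambda/r=\alpha\,c(S)$. The triangle inequality for the $\ell_\gamma$-norm yields
\[
\Bigl(\sum_Pc(P)^\gamma\Bigr)^{1/\gamma}
\le\Bigl(2^{-\delta/\gamma}+\frac{1280\,\alpha}{\delta}\Bigr)c(S)
\le\Bigl(2^{-\delta/2}+\frac\delta4\Bigr)c(S)\le c(S).
\]
The last step holds for $0\le\delta\le1$ by convexity. So $\mathcal P$ is a good split, and Lemma~\ref{lem:frame} applies.
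\end{proof}

\subsection{Approximate Kernels}

We use the definition of Lokshtanov et al.~\cite{LPRS}, in which the value of a solution is its cost capped at $k+1$. A \emph{$q$-approximate kernel} maps an instance in polynomial time to an instance whose size is bounded in the parameter. It must be possible to turn, in polynomial time, any $\beta$-approximate solution of the new instance into a $q\beta$-approximate solution of the original one.

\begin{proof}[Proof of Corollary~\ref{cor:kernel}]
We first bound the number of terminals. For \ESM{} it is at most $tp$. For \ZE{} we identify terminals with equal labels, which leaves at most $|D|$ of them; we also cap all distances at $k+1$. For \EMWC{} we discard components with at most one terminal. If more than $2k$ terminals remain, every solution has more than $k$ edges, and a trivial kernel will do.

Next, join each terminal to a new vertex by $k+1$ parallel edges, and let the new vertex take over its role as a terminal. A solution of cost at most $k$ cannot separate the two. So the capped optimum is unchanged, and the capacity is now $(k+1)|T|$.

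We output the sparsifier $H$ of Theorem~\ref{thm:eps}, with the same requirements and the same $k$. The optimum grows by a factor of at most $1+\eps$. For \ZE{} this is the definition of quality. For the two cut problems, label each vertex by its component in an optimal solution, and use the uniform metric. We get a labeling of $H$ with the same terminal labels and at most $1+\eps$ times the cost. Its edges of positive cost separate all pairs of terminals that were separated before.

Finally, a solution in $H$ of cost at most $k$ gives a solution of the input of no larger cost, by undoing the contractions. If its cost exceeds $k$, we return any feasible solution.
\end{proof}

The same proof applies to \textsc{Requirement Cut}, the generalization proposed in~\cite{BHML} in which each terminal set must meet a prescribed number of components.

\section{Hardness of Exact Sparsification}\label{sec:lower}

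In this section we prove Theorem~\ref{thm:lower}. Both parts come from one construction, which stores $2^d$ instances of \textsc{3-Coloring} in a network of small capacity.

\subsection{Order Constraints from a Metric}

Let $\Gamma$ be a weakly connected digraph on the label set $D$. Suppose that every label $a$ has an integer \emph{height} $h(a)$, and that heights strictly increase along arcs. Give the arc $aa'$ length $h(a')-h(a)$, and let $\mu$ be the shortest-path metric of the underlying undirected graph. Write $a\preceq a'$ if $\Gamma$ has a directed path, possibly trivial, from $a$ to $a'$. Then $\mu(a,a')\ge h(a')-h(a)$, with equality exactly when $a\preceq a'$.

A labeling $\varphi$ of a digraph is \emph{monotone} if $\varphi(z)\preceq\varphi(z')$ for every arc $zz'$. Summing the above inequality along paths gives the following.

\begin{lemma}\label{lem:order}
Let $G$ be the underlying multigraph of an arc-disjoint union of $W$ directed paths from a terminal $s$ to a terminal $s'$. Every labeling that extends $\tau$ costs at least $K=W\cdot\bigl(h(\tau(s'))-h(\tau(s))\bigr)$. It costs exactly $K$ if it is monotone, and at least $K+1$ otherwise.
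\end{lemma}

\subsection{The Construction}

Let $d\ge1$, and let $F_x$, for $x\in\{0,1\}^d$, be graphs with at most $n$ vertices. We regard the binary strings of length at most $d$ as the \emph{nodes} of a complete binary tree. Put $g=68$.

\medskip\noindent\textbf{Gadgets.}
Every node gets a gadget. Each vertex of a gadget lies in one of four rows, and has a \emph{type}. The gadget of an inner node has the rows
\[
\{w^-,y^-\},\qquad\{a^-_{b,i}\},\qquad\{a^+_{b,i}\},\qquad\{w^+,y^+\},
\]
where $b\in\{0,1\}$ and $1\le i\le g$. The type of a vertex is its name. The arcs are $w^-\to a^-_{b,i}$ and $a^+_{b,i}\to w^+$ for all $b$ and $i$, together with
\[
w^-\to y^+,\qquad y^-\to y^+,\qquad y^-\to w^+ .
\]

The gadget of a leaf $x$ uses rows 1 and 4 only. For each vertex $v$ of $F_x$, row 1 contains $v$, of type \emph{original}, and $v'$, of type \emph{copy}. Row 4 contains a vertex $e_{vv}$ of type \emph{equal} for each vertex $v$, and a vertex $e_{uv}$ of type \emph{unequal} for each edge $uv$. Each $e_{uv}$, also for $u=v$, receives arcs from $u$ and from $v'$.

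\medskip\noindent\textbf{Attachments.}
Split $\{1,\dots,g\}$ into four blocks of size $17$, one for each row. A row has at most $2g=\binom{17}{2}$ types. So in each of the two kinds of gadget we can give every type its own \emph{code}, which is a two-element subset of the block of its row.

For each vertex $z$ in the gadget of a node $xb$, and each $i$ in the code of $z$, add the arcs $a^-_{b,i}\to z\to a^+_{b,i}$. Here $a^\pm_{b,i}$ belong to the gadget of the parent $x$. The gadget of the root is attached in the same way to $2g$ new vertices $a^-_i,a^+_i$.

\medskip\noindent\textbf{The spine.}
Add vertices $s_0,\dots,s_N$, where $N=2^d$. The $i$-th leaf from the left has the interval $[i-1,i]$, and an inner node has the union of the intervals of its children. Let $s^-(x)$ and $s^+(x)$ be the spine vertices at the two ends of the interval of $x$.

The arcs inside a gadget, and those attaching it, are \emph{owned} by the parent of its node. For the root gadget they are owned by the root. For each arc $zz'$ owned by $x$, add new arcs $s^-(x)\to z$ and $z'\to s^+(x)$. This completes it to a path from $s^-(x)$ to $s^+(x)$. Add parallel arcs $s^-(x)\to s^+(x)$ until all nodes of equal depth have equally many such paths.

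The paths of one depth concatenate to paths from $s_0$ to $s_N$. Hence the digraph is an arc-disjoint union of $W=O(d+n^2)$ such paths. Let $G$ be its underlying multigraph. The terminals are $s_0$, $s_N$, and the vertices $a_i^\pm$, so the capacity is $O(W)$.

\medskip\noindent\textbf{The metric.}
Each terminal has a label of its own, which defines $\tau$. A leaf $x^*=x^*_1\cdots x^*_d$ and a proper 3-coloring $\chi$ of $F_{x^*}$ determine a \emph{canonical labeling} as follows. Call the prefixes of $x^*$ \emph{selected}.
\begin{itemize}
\item Let $x$ be the selected node of depth $j<d$, and let $b=x^*_{j+1}$. Its gadget vertex of type $z$ gets the label $(j,z,b)$.
\item Consider the other child of this node $x$. All gadget vertices in its subtree get the label $m_{j,b}$. So do all spine vertices in its interval, other than $s^-(x)$ and $s^+(x)$.
\item In the gadget of $x^*$, a vertex of type $z$ gets the label $(d,z,\chi(v))$ if it is $v$ or $v'$, and the label $(d,z,(\chi(u),\chi(v)))$ if it is $e_{uv}$.
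\end{itemize}
We say that a label $(j,z,\cdot)$ has depth $j$, and has the type, row, and code of $z$.

Let $D$ consist of the labels that arise in this way, over all choices of the graphs, of $x^*$, and of $\chi$. The arcs of $\Gamma$ are the images of all arcs under all canonical labelings, with loops omitted. Thus $|D|=O(d)$, and $\Gamma$ depends only on $d$. Every label lies on a directed path from $\tau(s_0)$ to $\tau(s_N)$.

Put $H_j=3(d-j)+1$, and assign heights as follows.
\begin{center}
\begin{tabular}{cccccc}
\toprule
depth $j$, row 1 & depth $j$, row 2 & $m_{j,1}$ & $m_{j,0}$ & depth $j$, row 3 & depth $j$, row 4\\
\midrule
$-H_j$ & $-H_j+1$ & $-H_j+2$ & $H_j-2$ & $H_j-1$ & $H_j$\\
\bottomrule
\end{tabular}
\end{center}
The labels of $a^\pm_i$ have height $\pm(H_0+1)$. Those of $s_0$ and $s_N$ have heights $-(H_0+2)$ and $H_0+2$. By induction on $j$, every canonical labeling has the following property.
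\begin{quote}
$(*)$ Let $x$ be the selected node of depth $j$. Then $s^-(x)$, and the vertices $a^-$ to which its gadget is attached, have height below $-H_j$. Likewise, $s^+(x)$ and the corresponding vertices $a^+$ have height above $H_j$.
\end{quote}

We check that heights increase along the arcs of $\Gamma$. Arcs inside a selected gadget lead to a higher row, and arcs that attach it are covered by $(*)$. Arcs that attach an unselected child of a selected node lead from row 2 to $m_{j,b}$, or from $m_{j,b}$ to row 3. All other gadget and attachment arcs become loops. Spine arcs added for a selected node are covered by $(*)$, or join two terminals in increasing order. A spine arc added for an unselected node becomes a loop, or leads from $s^-(x)$ to $m_{j,b}$, or from $m_{j,b}$ to $s^+(x)$, where $x$ is the last selected ancestor. Hence Lemma~\ref{lem:order} applies, with
\[
K=2W(H_0+2)=O\bigl(d(d+n^2)\bigr).
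\]

\subsection{Correctness}

Canonical labelings are monotone by the definition of $\Gamma$. The next lemma gives a converse.

\begin{lemma}\label{lem:select}
Let $\varphi$ be a monotone labeling that extends $\tau$. Then there is a leaf $x^*$ such that $F_{x^*}$ is 3-colorable, and for every $j<d$ some vertex has a label of the form $(j,z,x^*_{j+1})$.
\end{lemma}
\begin{proof}
Call a node of depth $j$ \emph{pinned} if every vertex of its gadget has a label of depth $j$ and of its own type. We find a path of pinned nodes from the root to a leaf.

\medskip\noindent\textbf{The root is pinned.}
Let $z$ be a vertex of the root gadget, with code $\{i,i'\}$. By monotonicity, $\varphi(z)$ lies on a directed path of $\Gamma$ from $\tau(a_i^-)$ to $\tau(a_i^+)$. The second label and the second-to-last label on this path both have depth $0$ and a code containing $i$. So they lie in the same row, have the same height, and must coincide. Thus $\varphi(z)$ is an end of the path, or a label of depth $0$ whose code contains $i$. The same holds for $i'$, with different ends. Hence $\varphi(z)$ has depth $0$ and code $\{i,i'\}$, which means that it has the type of $z$.

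\medskip\noindent\textbf{A pinned inner node chooses one bit.}
Let $x$ be pinned and have depth $j<d$. Write $\varphi(z)=(j,z,b_z)$ for the vertices of its gadget. A directed path between labels of depth $j$ stays within the heights $[-H_j,H_j]$. By $(*)$, we may therefore ignore the arcs that join these labels to the spine or to the parent.

Rows 1 and 2 differ in height by one. So $\varphi(w^-)\preceq\varphi(z)$, for $z$ in row 2, is witnessed by a single arc, which forces $b_z=b_{w^-}$. Similarly, $b_z=b_{w^+}$ for $z$ in row 3. The only relevant in-neighbors of $(j,y^+,b)$ are $(j,w^-,b)$ and $(j,y^-,b)$, both in row 1. This forces $b_{w^-}=b_{y^+}=b_{y^-}$. The only relevant out-neighbors of $(j,y^-,b)$ are $(j,y^+,b)$ and $(j,w^+,b)$, both in row 4. This forces $b_{y^-}=b_{w^+}$. Thus all bits $b_z$ have a common value $b$.

\medskip\noindent\textbf{The child $xb$ is pinned.}
The label $(j,a^-_{b,i},b)$ occurs only in canonical labelings that select child $b$. So its only relevant out-neighbors are labels of depth $j+1$ whose code contains $i$. The same holds for the in-neighbors of $(j,a^+_{b,i},b)$. The argument given for the root now applies to the gadget of $xb$.

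\medskip
We arrive at a pinned leaf $x^*$. Labels of depth $d$ have heights $\pm1$, and no label has height $0$. So every arc in the gadget of $x^*$ is mapped to an arc of $\Gamma$. The vertex $e_{vv}$ forces $v$ and $v'$ to carry the same color. For an edge $uv$, the vertex $e_{uv}$ forces $u$ and $v'$ to carry different colors. Hence $F_{x^*}$ is 3-colorable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
We begin with the second part. By Lemmas~\ref{lem:order} and~\ref{lem:select}, $\opt_G(\mu,\tau)\le K$ if and only if some $F_x$ is 3-colorable. The construction takes polynomial time, and $K+|D|$ is polynomial in $n+d$. Any list of instances can be padded to length $2^d$ by repetition. So this is an OR-cross-composition from \textsc{3-Coloring}. By Bodlaender et al.~\cite{BJK}, such a composition from an $\mathsf{NP}$-hard problem excludes a polynomial kernel, unless $\mathsf{NP}\subseteq\mathsf{coNP}/\mathsf{poly}$.

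For the first part, let each $F_x$ be a complete graph on three or on four vertices. Pad the construction so that $W$ is the same for all $2^{N}$ choices. The capacity is $O(d)$, and $K=O(d^2)$. For a leaf $x$, let $\mu_x$ be the restriction of $\mu$ that omits all labels $(j,z,b)$ with $j<d$ and $b\ne x_{j+1}$. By the same two lemmas, $\opt_G(\mu_x,\tau)=K$ if $F_x$ is a triangle, and $\opt_G(\mu_x,\tau)\ge K+1$ otherwise.

Let $\eps=1/(4K)$, and suppose that each of these networks has a metric sparsifier $H$ of quality $1+\eps$ with at most $m$ edges. In the two cases, $\opt_H(\mu_x,\tau)$ is at most $K+\frac14$ and at least $K+1$, respectively. Nonzero distances are at least one, so this remains true if we cap all edge weights at $K+1$. Let $\Delta=O(d)$ be the diameter of $\mu$, and round all weights up to multiples of $1/(4m\Delta)$. Every cost grows by at most $\frac14$.

The rounded graph therefore determines all the graphs $F_x$. It can be described with $O(m\log(2md))$ bits. There are $2^N$ choices to distinguish, so $m\log(2md)=\Omega(2^d)$, and $m=2^{\Omega(d)}$.
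\end{proof}

\section{Discussion}\label{sec:disc}

We showed that the multicuts, flows, and 0-extensions of a network have a common sparsifier of polynomial size for every quality above one. For 0-extensions, quality one requires exponential size. Several questions remain.

The first concerns the dependence on $\eps$. Our lower bound $2^{\Omega(1/\sqrt\eps)}$ leaves room for metric sparsifiers of size $f(\eps)\cdot C^{O(1)}$. It also says nothing about flows alone, for which size polynomial in $C/\eps$ might be possible.

The second concerns node capacities. The proof of Lemma~\ref{lem:ldd} uses that an edge borders at most two parts, whereas a node can border many. We do not know whether Theorems~\ref{thm:eps} and~\ref{thm:lin} hold for node-capacitated flows.

Finally, our bounds depend on the capacity $C$, as do those of~\cite{Chu,KW,Wah}. They are polynomial in $|T|$ when the terminal degrees are. They give no bound in terms of $|T|$ for arbitrary capacities, because Lemma~\ref{lem:frame} needs every nonempty boundary to have capacity at least one.

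\end{document}
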